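\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\SRW}{\textsf{SRW}}
\newcommand{\EL}{\mathrm{EL}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Cutoff phenomena on symmetric expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
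A family of Markov chains has cutoff if it approaches equilibrium within a window much shorter than its mixing time. Peres conjectured that the random walk has cutoff on all bounded-degree transitive expanders, and more generally on all bounded-degree transitive graphs whose relaxation time is of smaller order than their mixing time. Cutoff is known for the explicit expanders of Lubetzky and Sly and under near-optimal expansion, as in Ramanujan graphs. Here we show that any fixed spectral gap suffices when the graph has enough commuting symmetries. This proves the first conjecture for every Cayley graph of a group of order $n$ that has $n^{1-o(1)}$ conjugacy classes or an abelian subgroup of index $n^{o(1)}$, and it yields explicit cubic examples. We also disprove the more general conjecture, by an explicit family of $14$-regular Cayley graphs.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

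The distance of a Markov chain from equilibrium may remain almost maximal for a long time and then collapse over a far shorter one. This behavior is known as \emph{cutoff}.

Throughout, $G$ is a connected $\Delta$-regular graph on $n$ vertices with $\Delta\geq3$, and $(X_t)$ is either the simple random walk (\SRW) on $G$ or the lazy walk, which stays put with probability $\frac12$. Write $P$ for its transition matrix and $\pi$ for the uniform distribution, and set
\[ d_x(t)=\|P^t(x,\cdot)-\pi\|_\TV\,,\qquad \tmix(\epsilon;x)=\min\{t: d_x(t)<\epsilon\}\,.\]
The worst-case versions are $d(t)=\max_x d_x(t)$ and $\tmix(\epsilon)=\max_x\tmix(\epsilon;x)$, and $\tmix$ stands for $\tmix(\frac14)$. A family of such walks exhibits cutoff if
\[ \tmix(\epsilon)\big/\tmix(1-\epsilon)\to1\quad\mbox{ for every fixed $0<\epsilon<\tfrac12$}\,,\]
and the cutoff has \emph{window} $w$ if the two times differ by $O_\epsilon(w)$. The first instances were found in~\cite{DS,Aldous,AD}; see~\cite{LPW} for background.

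Let $\lambda$ be the largest absolute value of a nontrivial eigenvalue of $P$, and let $\gamma=1-\lambda$. We call a family of bounded-degree graphs \emph{expanders} if $\gamma$ is bounded away from $0$. For the lazy walk this is equivalent to edge expansion, by Cheeger's inequality. Cutoff forces the \emph{product condition} $\gamma\,\tmix\to\infty$, which expanders satisfy as they have $\tmix\asymp\log n$. Examples of Aldous and of Pak (see~\cite[Chapter 18]{LPW}) show that this condition is not sufficient in general. Peres~\cite{Peres} proposed that it does suffice in natural families, and two forms of his conjecture for the lazy walk are recorded in~\cite[Sections 1 and 3]{LS}:
\begin{enumerate}[\quad(A)]
\item Bounded-degree transitive expanders exhibit cutoff.
\item Bounded-degree transitive graphs that satisfy the product condition exhibit cutoff.
\end{enumerate}

Lubetzky and Sly proved cutoff for random regular graphs~\cite{LSrandom}, and then built the first explicit expanders with cutoff from a worst-case initial position~\cite{LS}. The latter graphs are far from transitive, and a variant of them has no cutoff. The first transitive examples are due to Lubetzky and Peres~\cite{LP}, who established cutoff on all Ramanujan graphs; other proofs appear in~\cite{Hermon,Ozawa}. Their theorem has been extended to Ramanujan complexes~\cite{LLP}, to graphs obeying a density bound on exceptional eigenvalues~\cite{GK}, to graphs whose spectrum is controlled by that of a suitable infinite cover~\cite{BL}, and very recently, by Altschuler~\cite{Alt}, to graphs in which all sets grow at the rate of the regular tree (long-range expanders). Each of these extensions asks for expansion that is essentially optimal in some sense. That is a property of a particular edge set, and it can be lost when the generators of a Cayley graph are changed.

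In another direction, Salez~\cite{Salez} gave a cutoff criterion for non-negatively curved chains, and the product condition has recently been shown to characterize cutoff for sufficiently sparse walks on nilpotent groups~\cite{HHS} and on abelian groups~\cite{BHS}. These results do not reach bounded-degree expanders, which in particular cannot be non-negatively curved~\cite{SalezNeg}.

Our first result replaces optimal expansion by symmetry. Let $k(\Gamma)$ denote the number of conjugacy classes of a finite group $\Gamma$, so that $k(\Gamma)/|\Gamma|$ is the probability that two uniform elements commute. Define
\begin{equation}\label{eq-m}
 m=m(G)=\min_{\Gamma\leq\Aut(G)}\ \frac{n}{\min_x|\Gamma x|}\cdot\frac{|\Gamma|}{k(\Gamma)}\,.
\end{equation}
Thus $1\leq m\leq n$, and $m$ is small if some nearly commutative group of automorphisms has only large orbits.

\begin{maintheorem}\label{thm-1}
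For every $0<\epsilon<\frac12$ there is a constant $C_\epsilon$ such that, whenever $\gamma>0$,
\[ \max_x\tmix(\epsilon;x)-\min_x\tmix(1-\epsilon;x)\leq C_\epsilon\,\frac{\log\Delta}{\gamma^2}\sqrt{\log n\,\log(2m)}\,.\]
In particular, every family of expanders with $m=n^{o(1)}$ exhibits cutoff, asymptotically at the same time from all initial positions.
\end{maintheorem}

The condition $m=n^{o(1)}$ cannot be relaxed to $m\leq n^\delta$ for any fixed $\delta>0$ (see the end of Section~\ref{sec-explicit}). Here are some cases in which it holds.

\begin{corollary}\label{cor-cases}
A family of expanders exhibits cutoff if its members are
\begin{enumerate}[\quad(i)]
\item Cayley graphs of groups with $n^{1-o(1)}$ conjugacy classes, or
\item Cayley graphs with $n^{1-o(1)}$ distinct eigenvalues, or
\item Cayley graphs of groups with an abelian subgroup of index $n^{o(1)}$, or
\item abelian covers of arbitrary graphs on $n^{o(1)}$ vertices.
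\end{enumerate}
\end{corollary}

Case (iii) includes the expanding semidirect products $\F_2^{p+1}\rtimes\mathrm{SL}_2(\F_p)$ of Alon, Lubotzky and Wigderson~\cite{ALW}. Case (iv) includes the expanding lifts by exponentially large abelian groups from~\cite{ACKM,JMOPT}, which need not be transitive. Theorem~\ref{thm-1} also gives the following strengthening of the main theorem of~\cite{LS}.

\begin{maintheorem}\label{thm-2}
There is an explicit family of $3$-regular Cayley expanders on which the \emph{\SRW} exhibits cutoff with window $O((\log n)^{3/4})$. Moreover, the same holds for \emph{every} family of expanders that are Cayley graphs of the same groups.
\end{maintheorem}

These cubic graphs are neither Ramanujan nor long-range expanders. As far as we know, Conjecture~(A) had not been verified before for all generating sets of any family of groups that admits expanders.

It is natural to ask whether the product condition could take the place of expansion in Theorem~\ref{thm-1}, as Conjecture~(B) predicts for transitive graphs. The transitive counterexamples to the product condition that we are aware of have unbounded degree. The sparsest, due to Blachar, Hermon and Salez~\cite{BHS}, has degree $a_n\log n$ with $a_n\to\infty$ arbitrarily slowly, which they show is optimal for abelian groups. In Section~\ref{sec-nocutoff} we bring the degree down to a constant.

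\begin{maintheorem}\label{thm-3}
There is an explicit family of $14$-regular Cayley graphs on which the lazy walk has $\gamma\,\tmix\asymp\sqrt{\log\log n}$ and yet does not exhibit cutoff. Thus Conjecture~\emph{(B)} is false. In fact
\[ \lim_{\epsilon\to0}\ \liminf_{n\to\infty}\ \tmix(\epsilon)\big/\tmix(1-\epsilon)=\infty\,,\]
and the underlying groups have abelian subgroups of index $n^{o(1)}$.
\end{maintheorem}

\section{Symmetric graphs with and without cutoff}

\subsection{Proof of Theorem~\ref{thm-1}: cutoff from symmetry}\label{sec-general}

The main step is to couple two walks so that, after a short time, one is the image of the other under an automorphism that moves no vertex very far. This is a coarse substitute for non-negative curvature, and it implies concentration by the martingale argument familiar from that setting (cf.~\cite{Ollivier} and~\cite[Proposition 2.4]{BHM}). The use of the spectral gap to finish the mixing follows an idea found in~\cite{Ozawa,Salez}.

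Fix a group $\Gamma$ attaining the minimum in~\eqref{eq-m}, and let
\[ q=n/\min_x|\Gamma x|\,,\qquad \kappa=|\Gamma|/k(\Gamma)\,,\]
so that $m=q\kappa$. Let $L$ be the least positive integer with $\lambda^L\leq1/(5m^2)$. Then
\begin{equation}\label{eq-L}
L=O\big(\gamma^{-1}\log(2m)\big)\,.
\end{equation}

We use two standard consequences of the spectral gap. First, if $\nu$ is a nonnegative measure of total mass $|\nu|\leq1$ with $\max_v\nu(v)\leq Q/n$, then by Cauchy--Schwarz
\begin{equation}\label{eq-l2}
\big\|\nu P^u-|\nu|\pi\big\|_1\leq\sqrt n\,\lambda^u\|\nu\|_2\leq\lambda^u\sqrt Q\,.
\end{equation}
Second, vertex sets $A,A'$ satisfy $\langle 1_A,P^L1_{A'}\rangle\geq|A||A'|/n-\lambda^L\sqrt{|A||A'|}$, and hence
\begin{equation}\label{eq-close}
\dist(A,A')\leq L\quad\mbox{ whenever }\ |A|,|A'|\geq n/(4m^2)\,.
\end{equation}

Let $B$ be the set of elements of $\Gamma$ whose conjugacy class has size at most $2\kappa$. Such sets go back to Neumann's work~\cite{Neumann} on the commuting probability.

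\begin{lemma}\label{lem-B}
The set $B$ has the following properties.
\begin{enumerate}[\quad(i)]
\item If $b$ is uniform on $B$ and independent of the walk, then for every vertex $x$ we have $\|\P_x(bX_L\in\cdot)-\pi\|_\TV<\frac14$.
\item If $b,b'\in B$ and $z=b'^{-1}b$, then for all vertices $v,v_0$,
\[ \dist(v,zv)\leq\dist(v_0,zv_0)+2L\,.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Summing the reciprocal of the class size over all elements of $\Gamma$ gives $k(\Gamma)$. Thus $|\Gamma|/\kappa\leq|B|+|\Gamma|/(2\kappa)$, that is, $|B|\geq|\Gamma|/(2\kappa)$. At most $|\Gamma|/|\Gamma x|$ elements of $\Gamma$ map $x$ to any given vertex, so the law $\nu$ of $bx$ satisfies
\[ \max_v\nu(v)\leq 2\kappa/|\Gamma x|\leq 2m/n\,.\]
Since $P$ is $\Gamma$-invariant, $bX_L$ has law $\nu P^L$. By~\eqref{eq-l2} its total-variation distance from $\pi$ is at most $\frac12\lambda^L\sqrt{2m}<\frac14$, proving~(i).

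For~(ii), let $H$ be the intersection of the centralizers of $b$ and $b'$. It commutes with $z$ and has index at most $4\kappa^2$ in $\Gamma$. Every $H$-orbit therefore has size at least $n/(4\kappa^2q)\geq n/(4m^2)$. Applying~\eqref{eq-close} to the orbits $Hv$ and $Hv_0$, we find $g\in H$ with $\dist(v,gv_0)\leq L$. Then also $\dist(zv,zgv_0)\leq L$, while
\[ \dist(gv_0,zgv_0)=\dist(gv_0,gzv_0)=\dist(v_0,zv_0)\,.\]
The triangle inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem-coupling}
For any vertices $x,y$ there is a coupling of walks $(X_t)$ and $(X'_t)$, started at $x$ and $y$, such that $\E\dist(X_t,X'_t)\leq\dist(x,y)+6L$ for all $t$.
\end{lemma}
\begin{proof}
We run the walks in rounds of $L$ steps. In each round, attach to the first walk a fresh uniform element $b\in B$, independent of its steps, and similarly attach $b'$ to the second walk. By Lemma~\ref{lem-B}(i), whatever the current positions are, the two pairs (element, path segment) can be coupled so that $bX=b'X'$ at the end of the round with probability at least $\frac12$. Let $N$ be the first round in which this occurs, so that $\E N\leq2$, and let $z=b'^{-1}b$ for that round. Then $X'_{NL}=zX_{NL}$.

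From time $NL$ on, let $X$ continue with fresh randomness and put $X'_t=zX_t$. Since $z$ preserves $P$, both processes are walks with the correct law. For $t\leq NL$ we trivially have $\dist(X_t,X'_t)\leq\dist(x,y)+2NL$. For $t>NL$, Lemma~\ref{lem-B}(ii) with $v_0=X_{NL}$ gives $\dist(X_t,X'_t)\leq\dist(x,y)+2NL+2L$. Now take expectations.
\end{proof}

\begin{corollary}\label{cor-conc}
Let $f$ be a $1$-Lipschitz function on $G$. For all vertices $x,y$, all $t\geq0$ and all $a>0$,
\begin{align}
\big|\E_xf(X_t)-\E_yf(X_t)\big|&\leq\dist(x,y)+6L\,,\label{eq-lip}\\
\P_x\big(f(X_t)-\E_xf(X_t)\geq a\big)&\leq\exp\Big(-\frac{a^2}{32L(t+L)}\Big)\,.\label{eq-conc}
\end{align}
\end{corollary}
\begin{proof}
The first bound is immediate from Lemma~\ref{lem-coupling}. For the second, let $t_j=jL\wedge t$ and consider the martingale $(P^{t-t_j}f)(X_{t_j})$ for $0\leq j\leq\lceil t/L\rceil$. Given the walk up to time $t_{j-1}$, any two possible values of $X_{t_j}$ are within distance $2L$. By~\eqref{eq-lip}, the next increment therefore ranges over an interval of length at most $8L$. The Azuma--Hoeffding inequality bounds the probability in~\eqref{eq-conc} by $\exp\big(-2a^2/(\lceil t/L\rceil(8L)^2)\big)$, as required.
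\end{proof}

We can now bound the window. Let $T=\tmix(\epsilon)$, and note that $T\geq1$ and $T=O_\epsilon(\gamma^{-1}\log n)$ by~\eqref{eq-l2}. Set
\[ a=\sqrt{32L(T+L)\log(4/\epsilon)}\,,\qquad Q=2\Delta^{3a+1}/\epsilon\,,\]
and let $u$ be the least positive integer with $\lambda^u\sqrt Q\leq\epsilon$. Then $a\geq7L$, and the right-hand side of~\eqref{eq-conc} is at most $\epsilon/4$ for all $t\leq T$. By~\eqref{eq-L} and $m\leq n$,
\[ u+1=O_\epsilon\big(\gamma^{-1}a\log\Delta\big)=O_\epsilon\Big(\gamma^{-2}\log\Delta\,\sqrt{\log n\,\log(2m)}\Big)\,.\]
It thus suffices to show that $\tmix(1-\epsilon;y)\geq s$ for every $y$, where $s=T-1-u$. We may assume that $s\geq0$.

Choose $x$ with $d_x(T-1)\geq\epsilon$, and let $A=\{v:P^s(x,v)>Q/n\}$, so that $|A|\leq n/Q$. Applying~\eqref{eq-l2} to the restriction of $P^s(x,\cdot)$ to the complement of $A$ gives
\[ \epsilon\leq d_x(s+u)\leq\P_x(X_s\in A)+\tfrac12\lambda^u\sqrt Q\,,\]
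whence $\P_x(X_s\in A)\geq\epsilon/2$. The function $f=\dist(\cdot,A)$ vanishes on this event, so~\eqref{eq-conc} applied to $-f$ forces $\E_xf(X_s)<a$.

Now let $y$ be any vertex. By~\eqref{eq-close} the orbit $\Gamma y$ contains a vertex within distance $L$ of $x$. Since $d_y(\cdot)$ depends only on this orbit, we may assume $\dist(x,y)\leq L$. Then $\E_yf(X_s)\leq a+7L\leq2a$ by~\eqref{eq-lip}, and so by~\eqref{eq-conc}
\[ \P_y\big(f(X_s)\leq3a\big)\geq1-\epsilon/4\,.\]
On the other hand, $\pi(f\leq3a)\leq\Delta^{3a+1}|A|/n\leq\epsilon/2$. Hence $d_y(s)>1-\epsilon$, and the bound on the window follows.

Finally, a ball of radius $t$ has at most $\Delta^{t+1}$ vertices, so $\tmix(1-\epsilon;x)\geq\log_\Delta(\epsilon n)-1$ for all $x$. For expanders with $m=n^{o(1)}$ the window is $o(\log n)$, and this concludes the proof of Theorem~\ref{thm-1}.\qed

\begin{proof}[Proof of Corollary~\ref{cor-cases}]
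In case~(i), the group acts transitively on its Cayley graph, so $m\leq n/k(\Gamma)$. In case~(ii), decomposing the regular representation shows that the number of distinct eigenvalues is at most $\sum_\rho\dim\rho$, summed over the irreducible representations. By Cauchy--Schwarz this is at most $\sqrt{k(\Gamma)n}$, so we are in case~(i). In cases~(iii) and~(iv) an abelian group acts freely with $n^{o(1)}$ orbits, and $m$ is at most the number of these orbits.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-2}: explicit cubic Cayley expanders}\label{sec-explicit}

For a ring $R$ with unit, let $\EL_4(R)$ be the group generated by the elementary $4\times4$ matrices $e_{ij}(a)$, where $a\in R$ and $i\neq j$ are indices in $\Z_4$. Ershov and Jaikin-Zapirain~\cite{EJ} proved that $\EL_4(R)$ has Kazhdan's property~(T) for every finitely generated associative ring $R$ with unit. We will also use two standard facts (see~\cite{Lubotzky}). Property~(T) passes from a finite-index subgroup to the whole group. Furthermore, a fixed finitely supported symmetric step distribution whose support generates a group with property~(T) has second eigenvalue bounded away from $1$ on all its finite quotients.

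The graphs are built as follows.
\begin{enumerate}[\quad1.]
\item Let $R=\F_2\langle\xi,\zeta\rangle$ be the free associative algebra on two letters, $I$ the ideal generated by $\xi$ and $\zeta$, and $R_k=R/I^{2k}$.
\item Let $\alpha$ be the automorphism of $R$ given by $\xi\mapsto\zeta$ and $\zeta\mapsto\xi+\zeta$. It has order $3$ and preserves $I$.
\item Let a generator $\tau$ of $\Z_{12}$ act by $e_{ij}(a)\mapsto e_{i+1,j+1}(\alpha(a))$, and set
\[ \Lambda=\EL_4(R)\rtimes\Z_{12}\,,\qquad \Lambda_k=\EL_4(R_k)\rtimes\Z_{12}\,.\]
\item Let $G_k$ be the Cayley graph of $\Lambda_k$ with respect to $S=\{\tau,\tau^{-1},\beta\}$, where $\beta$ is the involution $e_{12}(1+\xi)$.
\end{enumerate}

\begin{claim}
The graphs $G_k$ are expanders for the \emph{\SRW}.
\end{claim}
\begin{proof}
As $3$ and $4$ are coprime, the conjugates of $\beta$ by powers of $\tau$ are all the matrices $e_{i,i+1}(a)$ with $a\in\{1+\xi,\,1+\zeta,\,1+\xi+\zeta\}$. These three elements span $1,\xi,\zeta$ over $\F_2$. The identities $e_{ij}(a)e_{ij}(a')=e_{ij}(a+a')$ and $[e_{ij}(a),e_{jl}(a')]=e_{il}(aa')$ for distinct $i,j,l$ then produce every elementary matrix. Hence $S$ generates $\Lambda$.

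The subgroup generated by $S^2$ contains every word of even length in $S$. In particular it contains $\beta$, which is a commutator, and then $\tau=(\tau\beta)\beta$. So $S^2$ generates $\Lambda$ as well. Since $\Lambda$ has property~(T), the second eigenvalue of $P^2$, which is $\lambda^2$, is bounded away from $1$.
\end{proof}

Since $\dim R_k=4^k-1$, we have $2^{4^k-1}\leq|\Lambda_k|\leq12\cdot2^{16\cdot4^k}$, so $\log n\asymp4^k$. The kernel of reduction modulo $I^k$ on $\EL_4(R_k)$ consists of matrices $1+Y$ in which $Y$ has entries in $I^k$. Any two such matrices $Y$ multiply to zero, so this kernel is abelian. Its index in $\Lambda_k$ is at most $12\cdot2^{16\cdot2^k}$. Therefore \emph{every} Cayley graph of $\Lambda_k$ has $\log m=O(\sqrt{\log n})$, and Theorem~\ref{thm-1} yields Theorem~\ref{thm-2}.\qed

\medskip
Since $\tau^{12}=1$, no geodesic word in $G_k$ contains $\tau^7$. Balls of radius $t$ thus have size $O((2-c)^t)$ for a fixed $c>0$. It follows that the $G_k$ are not long-range expanders, and hence by~\cite{Alt} they are not Ramanujan for large $k$.

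\begin{remark*}
To see that the hypothesis $m=n^{o(1)}$ is sharp, fix $\delta>0$ and let $H$ range over a family of expanders without cutoff, as in~\cite[Section 2.2]{LS}. Take the least $k$ with $|G_k|\geq|H|^{2/\delta}$, so that $\log|G_k|=O_\delta(\log|H|)$. Consider the walk that makes one step on $H$ and, independently, $j$ steps on $G_k$ per time unit. This is the \SRW\ on a bounded-degree expander (with loops and multiple edges, which do not affect Section~\ref{sec-general}). In the obvious notation, it satisfies
\[ d_H(t)\leq d(t)\leq d_H(t)+d_{G_k}(jt)\,.\]
If $j$ is a large enough constant, the last term is $o(1)$ while $d_H(t)$ is still $1-o(1)$, so there is no cutoff. Yet $m\leq|H|\,|G_k|^{o(1)}\leq n^\delta$.
\end{remark*}

\subsection{Proof of Theorem~\ref{thm-3}: transitive graphs without cutoff}\label{sec-nocutoff}

We will build a group $K$ with four subgroups that are averaged over in an order dictated by a walk around a $4$-cycle. Each turn around the cycle contracts $L^2$-distances by a fixed factor, which gives the spectral gap. However, the distribution becomes \emph{exactly} uniform only once the winding number has covered a range of length about $r$. With a huge number of copies of $K$ the slightest bias is detectable, so mixing must wait for this event, and its time is not concentrated.

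As in Pak's example, cutoff is thus destroyed by an event that completes the mixing at a random time. The role of the range is as in lamplighter walks~\cite{PR}, and the device of applying different subgroups at distant sites of a wreath product is borrowed from~\cite{KP,BZ}.

Let $r\to\infty$, let $p$ be the least prime exceeding $3r^2$, and set
\[ F=\mathrm{PSL}_2(\F_p)\,,\quad \Omega=\Z_r^2\,,\quad \Theta=\Z_{r2^{r^3}}\times\Z_r\,,\quad h=4^{r^4}\,,\quad M=4h\,.\]
The group $\Theta$ acts on $\Omega$ by translations, via reduction modulo $r$. (The factor $2^{r^3}$ serves only to provide a large abelian subgroup.) The construction is as follows.
\begin{enumerate}[\quad1.]
\item Let $K=F^\Omega\rtimes\Theta$, with product
\[ (\phi,\theta)(\phi',\theta')=\big(\phi\cdot\phi'(\cdot-\theta),\,\theta+\theta'\big)\,.\]
We call $\phi(\omega)$ the value of the \emph{lamp} $\omega$, and $\omega-\theta\in\Omega$ the \emph{relative position} of this lamp.
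\item Let $K_0$ and $K_2$ be the first and second factors of $\Theta$, with generating sets $S_0=\{\pm(1,0)\}$ and $S_2=\{\pm(0,1)\}$.
\item Let $D_1=\{(i,i):i\in\Z_r\setminus\{0\}\}$ and $D_3=\{(i,i+1):i\in\Z_r\}$. For $j=1,3$, let $K_j\leq F^\Omega$ consist of the configurations that are trivial on $D_j$. Fix a bijection $\iota:\Omega\to\{1,\ldots,r^2\}$ and let $S_j=\{\psi_j^{\pm1},\chi_j^{\pm1}\}\subset K_j$, where
\[ \psi_j(\omega)=\begin{pmatrix}1&1\\0&1\end{pmatrix}\,,\quad \chi_j(\omega)=\begin{pmatrix}1&0\\\iota(\omega)&1\end{pmatrix}\quad\mbox{ for $\omega\notin D_j$}\,.\]
\item Let $\Gamma=K\wr\Z_M$, whose elements are pairs $(\eta,z)$ with $\eta\in K^{\Z_M}$ and $z\in\Z_M$. Let $G$ be its Cayley graph in which a move either changes $z$ by $\pm1$, or multiplies $\eta(z-jh)$ on the right by an element of $S_j$, for some $j\in\{0,1,2,3\}$.
\end{enumerate}
The degree of $G$ is $2+2+4+2+4=14$. From now on the subscripts of $K_j$, $S_j$ and $D_j$ are integers read modulo $4$.

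For odd $j$, the set $S_j$ generates $K_j$. Indeed, each pair $(\psi_j(\omega),\chi_j(\omega))$ with $\omega\notin D_j$ generates the nonabelian simple group $F$. The squared traces $(2+\iota(\omega))^2$ of their products are distinct modulo $p$, so no two of these pairs are related by an element of $\Aut(F)=\mathrm{PGL}_2(\F_p)$. By a lemma of Hall~\cite{Hall}, pairwise inequivalent generating pairs of a nonabelian finite simple group jointly generate the full direct power.

Note that $\log|K|\asymp r^3$, so $\log n\asymp r^3h$ and $\log\log n\asymp r^4$. If $\Theta_0$ is the kernel of $\Theta\to\Omega$, then $\Theta_0^{\Z_M}$ is an abelian subgroup of $\Gamma$ of index
\[ M\big(r^2|F|^{r^2}\big)^M=\exp\big(O(hr^2\log r)\big)=n^{o(1)}\,.\]

We first examine a single copy of $K$. Let $j_1,\ldots,j_k$ be a nearest-neighbor path in $\Z$, and let $g_i$ be independent uniform elements of $K_{j_i}$. If $j_i$ is odd, say that a lamp is \emph{exposed} at step $i$ if its relative position in $g_1\cdots g_{i-1}$ lies outside $D_{j_i}$. Exposure is determined by the $g_i$ with $j_i$ even. Conditioned on these elements, the lamps that are ever exposed have independent uniform values in $g_1\cdots g_k$, and all other lamps are trivial.

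\begin{lemma}\label{lem-helix}
Let $r\geq3$, and suppose that the path $j_1,\ldots,j_k$ takes exactly $w$ distinct values.
\begin{enumerate}[\quad(i)]
\item If $w\geq4r$, then $g_1\cdots g_k$ is uniform on $K$.
\item If $w\leq2r+1$, then with probability at least $r^{-k}$ some lamp is never exposed.
\item If $w\geq5$, then the operator $f\mapsto\E f(\,\cdot\,g_1\cdots g_k)$ has norm at most $r^{-1/2}$ on the mean-zero functions in $L^2(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For odd $j$ define $\sigma_j\in\Omega$ by
\[ \sigma_{4i+1}=(i,i)\,,\qquad\sigma_{4i+3}=(i,i+1)\,.\]
Then $\sigma_j\in D_j$ unless $j\equiv1\pmod{4r}$. For even $e$, the points $\sigma_{e-1}$ and $\sigma_{e+1}$ lie in a single $K_e$-orbit, which is a row or a column of $\Omega$. This orbit contains no other point of $D_1\cup D_3$.

For~(i), suppose that some lamp is never exposed. At the first odd term $j$ of the path, its relative position is in $D_j$, so it equals $\sigma_{j+4c}$ for some integer $c$. Two successive odd terms are separated by a single even term $e$, and both belong to $\{e-1,e+1\}$. By the above property of the orbits and induction, the relative position is $\sigma_{j+4c}$ at \emph{every} odd term $j$, with the same $c$. Since $w\geq4r$, some term has $j+4c\equiv1\pmod{4r}$, and there the lamp is exposed, a contradiction. Thus the lamp configuration is uniform given the even-labeled $g_i$. Their sum is uniform on $\Theta$, because both $K_0$ and $K_2$ occur. This proves~(i).

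For~(ii), choose $c$ such that all $j_i+4c$ lie in $[2,4r]$. If the path has no odd term, nothing is exposed. Otherwise, follow the lamp whose relative position at the first odd term $j$ is $\sigma_{j+4c}$. Between successive odd terms $j$ and $j'$, this position is resampled uniformly in an orbit of size $r$, and so it passes from $\sigma_{j+4c}$ to $\sigma_{j'+4c}$ with conditional probability $1/r$. If this happens every time, the lamp is never exposed.

For~(iii), let $\Pi_j$ and $\Pi$ be the orthogonal projections of $L^2(K)$ onto the functions that are right-invariant under $K_j$ and under $F^\Omega$, respectively. The operator in question is $\Pi_{j_1}\cdots\Pi_{j_k}$. As $F^\Omega$ is normal, $\Pi$ commutes with every $\Pi_j$, so we may treat the range and the kernel of $\Pi$ separately. On the range, which is $L^2(\Theta)$, the projections $\Pi_1,\Pi_3$ are the identity, while $\Pi_0,\Pi_2$ commute and their product annihilates mean-zero functions. Both $\Pi_0$ and $\Pi_2$ occur, so this part contributes nothing.

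For the kernel, let $U_v$ denote right translation by $v\in K_2$. If $v\neq0$ then $D_1\cap(D_1+v)=\emptyset$, so averaging over $K_1$ and then over its conjugate by $v$ amounts to averaging over $F^\Omega$. Thus $\Pi_1U_v\Pi_1=\Pi U_v$, which vanishes on $\ker\Pi$. Averaging over $v$ gives $\Pi_1\Pi_2\Pi_1=\frac1r\Pi_1$ on $\ker\Pi$. Hence $\Pi_1\Pi_2$ and $\Pi_2\Pi_1$ have norm at most $r^{-1/2}$ there. Since $w\geq5$, one of these two occurs as a pair of consecutive factors.
\end{proof}

We turn to the lazy walk $X_t=(\eta_t,z_t)$ on $G$, which by transitivity we may start at the identity. It can be generated by choosing an independent \emph{type} for each step:
\begin{itemize}
\item With probability $\frac1{28}$ each, $z$ increases or decreases by $1$.
\item With probability $|S_j|/14$ the step has type $j\in\{0,1,2,3\}$. Then $\eta(z-jh)$ is multiplied by the identity with probability $\frac12$, and by a uniform element of $S_j$ otherwise.
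\item With the remaining probability $\frac1{14}$, nothing happens.
\end{itemize}
We call the sequence of types the \emph{schedule}. It determines the lift $Z_t\in\Z$ of $z_t$, a random walk whose steps have variance $\frac1{14}$. Given the schedule, the coordinates of $\eta_t$ are independent.

Fix a \emph{site} $x\in\{0,\ldots,M-1\}$, and call $x+jh$ its $j$th \emph{station}, for $j\in\Z$. The coordinate $\eta(x)$ can change only through a step of type $j\bmod4$ made while $Z$ is at the $j$th station. A \emph{sojourn} of $x$ with \emph{label} $j$ begins when $Z$ is at the $j$th station and the previously visited station, if any, is a different one. It is completed when the next sojourn begins. The successive labels form a nearest-neighbor path. The \emph{weight} of a sojourn with label $j$ is the number of steps of type $j\bmod4$ made at the $j$th station during it. A completed sojourn is \emph{long} if its weight is at least $\sqrt h$, and \emph{short} otherwise.

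Given the schedule, $\eta_t(x)$ is a product of independent increments, one per sojourn. The increment of a sojourn with label $j$ is a lazy walk on $(K_j,S_j)$ run for as many steps as the weight. This walk has spectral gap at least $c/|K_j|^2$ by Cheeger's inequality, and $|K_j|\leq h^{1/10}$ for large $r$. Consequently,
\begin{equation}\label{eq-long}
\mbox{the increment of a long sojourn is $h^{-2}$-close to uniform on $K_j$}
\end{equation}
in total variation.

For fixed $s>0$ let $t_s=\lfloor14s(rM)^2\rfloor$. By the \emph{range} of $Z$ up to a given time we mean $\max Z-\min Z$. By Donsker's theorem, the range up to time $t_s$, divided by $rM$, converges in law to the range $\cR_s$ of a standard Brownian motion on $[0,s]$.

\begin{claim}\label{clm-regular}
With probability $1-o(1)$ the schedule is \emph{regular} up to time $t_s$, meaning that by then no site begins more than $r^3$ sojourns, no site completes more than two short sojourns, and at most $h^{3/4}$ sites complete any short sojourn.
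\end{claim}
\begin{proof}
Observe $Z$ at its successive visits to different points of $\frac h2\Z$. Each completed sojourn of any site traverses an interval of length $h$, and so contains a step of this coarse walk. The durations of the coarse steps are i.i.d., and by Kolmogorov's inequality each exceeds $h^2$ with probability at least $1-\frac4{14}$. As $t_s=O(r^2h^2)$, with high probability only $O(r^2)$ coarse steps are made by time $t_s$. This gives the first property.

When $Z$ is at the station of the current sojourn, the next step adds to the weight with probability at least $\frac17$. With probability $\frac1{14h}$ it starts an excursion that reaches another station before returning. Hence the weight is geometric with success probability at most $\frac1{2h}$, and given the past, each sojourn is short with probability at most $h^{-1/2}$. The probability that some site has three short sojourns among its first $r^3$ is thus at most $M(r^3h^{-1/2})^3=o(1)$. The expected number of sites with a short sojourn among their first $r^3$ is at most $Mr^3h^{-1/2}=o(h^{3/4})$, and Markov's inequality completes the proof.
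\end{proof}

Suppose that the schedule is regular up to some time, and that the range of $Z$ by then is at least $aM$ for an integer $a\geq1$. Then every site has seen at least $4a$ distinct labels. Deleting its unfinished sojourn and its short ones leaves at most three runs of consecutive sojourns. Therefore
\begin{equation}\label{eq-run}
\begin{array}{c}\mbox{every site has a run of consecutive long sojourns}\\
\mbox{whose labels take at least $(4a-3)/3$ values.}\end{array}
\end{equation}

\begin{lemma}\label{lem-gap}
The lazy walk on $G$ has $\gamma\asymp h^{-2}$.
\end{lemma}
\begin{proof}
On functions of $z$ alone, $P$ acts as a lazy walk on $\Z_M$, whose gap has order $h^{-2}$. Let $\mathcal H$ be the orthogonal complement of these functions. It consists of those $f$ for which every $f(\cdot,z)$ has mean zero.

Put $t=14M^2$. The operator $P^t$ is the average, over schedules, of the contractions $\mathcal Tf(g)=\E[f(gX_t)\mid\mbox{schedule}]$. Let $\mathcal T_x$ be the analogous operator on $L^2(K)$ defined by the conditional law of $\eta_t(x)$. Then $(\mathcal Tf)(\cdot,z)$ is obtained from $f(\cdot,z+Z_t)$ by applying the tensor product of the $\mathcal T_x$, with $\mathcal T_x$ acting on coordinate $z+x$. Each $\mathcal T_x$ is doubly stochastic, so the norm of $\mathcal T$ on $\mathcal H$ is at most the largest norm of a $\mathcal T_x$ on mean-zero functions.

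By Donsker's theorem and Claim~\ref{clm-regular}, with probability at least some constant $c>0$ the schedule is regular and $Z$ has range at least $5M$ by time $t$. On this event, \eqref{eq-run}, \eqref{eq-long} and Lemma~\ref{lem-helix}(iii) show that all these norms are at most $r^{-1/2}+2r^3h^{-2}\leq\frac12$. So $P^t$ has norm at most $1-c/2$ on $\mathcal H$. Since $P$ is self-adjoint, its eigenvalues on $\mathcal H$ are at most $1-c'h^{-2}$ in absolute value, for a constant $c'>0$.
\end{proof}

\begin{lemma}\label{lem-profile}
For every fixed $s>0$,
\[ \P(\cR_s<\tfrac12)\leq\liminf_{r\to\infty}d(t_s)\leq\limsup_{r\to\infty}d(t_s)\leq\P(\cR_s\leq4)\,.\]
\end{lemma}
\begin{proof}
For the upper bound, let $s'<s$ and condition on a regular schedule up to time $t_{s'}$ for which $Z$ has range at least $4rM$. By~\eqref{eq-run}, each site has a run of long sojourns with at least $4r$ distinct labels. By~\eqref{eq-long} and Lemma~\ref{lem-helix}(i), the product of the increments in this run is $r^3h^{-2}$-close to uniform on $K$, and hence so is $\eta_{t_{s'}}(x)$. The whole configuration $\eta_{t_{s'}}$ is therefore within $Mr^3h^{-2}=o(1)$ of uniform.

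If $\eta$ is uniform and independent of $z$, it remains so as the walk continues, and the remaining $t_s-t_{s'}\gg M^2$ steps mix $z$. This gives $\limsup d(t_s)\leq\P(\cR_{s'}\leq4)$. Now let $s'\uparrow s$.

For the lower bound, let $Y$ be the number of pairs $(x,\omega)$ such that the lamp $\omega$ of $\eta(x)$ is trivial. Under $\pi$ its mean is $Mr^2/|F|$. Both under $\pi$ and given the schedule, $Y$ is a sum of $M$ independent variables in $[0,r^2]$, so its standard deviation is at most $r^2\sqrt M$.

Condition on a regular schedule up to time $t_s$ for which $Z$ has range at most $rM/2$. Each site has then seen at most $2r+1$ distinct labels. Consider a site with no short sojourns, and replace the increments of its completed sojourns by uniform ones. By~\eqref{eq-long} this changes the expected number of trivial lamps by at most $r^5h^{-2}$. Given the even-labeled increments, each lamp at this site is of one of three kinds:
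\begin{itemize}
\item It is exposed in a completed sojourn. Its value is then uniform on $F$.
\item It is exposed only in the unfinished sojourn. Its value is then a lazy symmetric walk on $F$ started at the identity. Such a walk has nonnegative eigenvalues, so the lamp is trivial with probability at least $1/|F|$.
\item It is never exposed, and so it is trivial.
\end{itemize}
Exposure does not depend on the increment of the unfinished sojourn. Thus Lemma~\ref{lem-helix}(ii) applies, and a lamp of the third kind exists with probability at least $r^{-r^3}$. Summing over the sites with no short sojourns,
\[ \E[Y\mid\mbox{schedule}]\geq(M-h^{3/4})\Big(\frac{r^2}{|F|}+\frac12r^{-r^3}-r^5h^{-2}\Big)\geq\frac{Mr^2}{|F|}+h^{7/8}\]
for large $r$, since $r^{r^3}=h^{o(1)}$. By Chebyshev's inequality, the event $\{Y\geq Mr^2/|F|+\frac12h^{7/8}\}$ has probability $1-o(1)$ given such a schedule, and probability $o(1)$ under $\pi$. These schedules have total probability at least $\P(\cR_s<\frac12)-o(1)$, as required.
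\end{proof}

The lower bound in Lemma~\ref{lem-profile} tends to $1$ as $s\to0$, and the upper bound tends to $0$ as $s\to\infty$. Hence $\tmix\asymp r^2h^2$, and Lemma~\ref{lem-gap} gives
\[ \gamma\,\tmix\asymp r^2\asymp\sqrt{\log\log n}\,.\]
On the other hand, both bounds lie strictly between $0$ and $1$ for every $s$. Given $s>1$, take any positive $\epsilon$ smaller than both $\P(\cR_s<\frac12)$ and $\P(\cR_1>4)$. For large $r$ we then have $\tmix(\epsilon)>t_s$ and $\tmix(1-\epsilon)\leq t_1$, so that
\[ \liminf_{r\to\infty}\ \tmix(\epsilon)\big/\tmix(1-\epsilon)\geq s\,.\]
As $s$ was arbitrary, Theorem~\ref{thm-3} follows.\qed

\section{Concluding remarks and open problems}
\begin{itemize}
\item Conjecture~(A) remains open in general. By Theorem~\ref{thm-1}, any counterexample must have $m\geq n^c$ along a subsequence, for some $c>0$. A natural next case is that of arbitrary expanding generators of $\mathrm{SL}_2(\F_p)$, a group with only $O(n^{1/3})$ conjugacy classes.

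\item The proof of Theorem~\ref{thm-1} uses only that $P$ is symmetric, $\Gamma$-invariant and supported on edges and loops. The cutoff therefore survives every invariant reweighting of the edges that retains a spectral gap.

\item Theorem~\ref{thm-1} bounds the window without locating it. We do not know whether $\tmix/\log n$ converges for the graphs of Theorem~\ref{thm-2}, nor whether their window has order $\sqrt{\log n}$.

\item The graphs in Theorem~\ref{thm-3} satisfy the product condition by a small margin. It would be interesting to determine how fast $\gamma\,\tmix$ can grow on bounded-degree transitive graphs without cutoff, and whether the degree can be lowered to $3$.
\end{itemize}

\end{document}
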